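\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\db}{\overline{\partial}}
\newcommand{\dd}{i\partial\overline{\partial}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}

\title{Complete asymptotics for the Bergman kernel at finite type points of Levi corank at most two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: We prove that the semiclassical Bergman kernel of a smooth plurisubharmonic weight has a complete asymptotic expansion at every point of finite type where the Levi form has corank at most two. This covers all finite type points in complex dimension two, with no assumption of homogeneity, symmetry or convexity. The expansion is in fractional powers of $h$, and its coefficients are series in $1/\log(1/h)$. These series are realized by truncation, as analytic symbols are, and they determine the kernel modulo $O(h^\infty)$.

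\section{Introduction}

Let $\Omega\subset\C^n$ be open and pseudoconvex, and let $\Phi\in C^\infty(\Omega;\mathbf R)$ be plurisubharmonic (psh). Write $H_\Phi(\Omega)$ for the space of holomorphic functions in $L^2(\Omega,e^{-2\Phi/h}dV)$. We study the Bergman kernel on the diagonal,
$$
K_h(x_0)=\sup\left\{|g(x_0)|^2e^{-2\Phi(x_0)/h};\ g\in H_\Phi(\Omega),\ \|g\|\le1\right\},\qquad h\to0^+.
$$
Where the Levi form of $\Phi$ is positive definite, $K_h$ has an expansion in integer powers of $h$ \cite{Cat99,Z98,BBSj,HM}. For analytic $\Phi$ it is a classical analytic symbol \cite{RSV,Del}. Deleporte, Hitrik and Sj\"ostrand \cite{DHS} gave a direct proof of this last fact, motivated by the wish to reach weights whose Levi form degenerates.

The natural hypothesis at a degenerate point is finite type in the sense of D'Angelo \cite{DA}. For weights, it says that there is an integer $T$ such that
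\begin{equation}\label{type}
\ord_0\Delta(\Phi\circ\gamma)\le T\ord_0(\gamma-x_0)-2
\end{equation}
for all nonconstant holomorphic germs $\gamma:(\C,0)\to(\C^n,x_0)$. For $n=1$, Marinescu and Savale \cite{MS} obtained a complete expansion at such points. Hsiao and Savale \cite{HS} proved the counterpart for domains in $\C^2$. In higher dimension, complete expansions have been obtained under extra assumptions: torus invariance \cite{Kam,CKN}, or a quasihomogeneous model of finite type, as in the recent work of Chiang \cite{Chi}, which is the closest to ours. In general no anisotropic dilation leads to a model of finite type, and powers of $h$ do not suffice. For Herbort's weight $|z_1z_2|^2+|z_1|^6+|z_2|^6$, the size of $K_h(0)$ is $(h\log(1/h))^{-1}$, see \cite{Her,Chi}.

An infinite series in $1/\log(1/h)$ hides all further powers of $h$, unless one has a rule for summing it. We therefore introduce the following class. A \emph{logarithmic symbol} is a formal series $a=\sum_{l\ge l_0}a_lL^{-l}$, $l_0\in\Z$, with real coefficients, such that
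\begin{equation}\label{symb}
\text{for every }\varepsilon>0,\qquad |a_l|\le C_\varepsilon\,\varepsilon^l\,l!,\quad l\ge0.
\end{equation}
Its \emph{realization} is
$$
a(L)=\sum_{l_0\le l\le L}a_lL^{-l},\qquad L=\log(1/h).
$$
This imitates the realization of analytic symbols in \cite{Sj82}. By (\ref{symb}), truncating at another positive multiple of $L$ changes $a(L)$ by $O(h^\infty)$ only. Moreover, $a(L)=O(L^{-\infty})$ forces $a=0$.

Our main result is as follows.

\begin{theo}\label{main}
Assume that $x_0$ is of finite type and that the Levi form of $\Phi$ at $x_0$ has at most two zero eigenvalues. Then there exist $\kappa\in\mathbf Q$, an integer $p\ge1$, and logarithmic symbols $a^0\ne0,a^1,a^2,\dots$ such that for every $J\geq 0$,
\begin{equation}\label{exp}
K_h(x_0)=h^{-\kappa}\Big(\sum_{j=0}^Jh^{j/p}\,a^j\big(\log(1/h)\big)+o(h^{J/p})\Big).
\end{equation}
For given $p$ the expansion is unique, and it depends only on the Taylor series of $\Phi$ at $x_0$.
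\end{theo}

\begin{cor}\label{cor}
Let $\mathcal L$ be a holomorphic line bundle with a smooth semipositive metric on a projective manifold $X$. The Bergman density of $H^0(X,K_X\otimes\mathcal L^k)$ has an expansion {\rm(\ref{exp})}, with $h=1/k$, at every finite type point where the curvature has corank at most two. On a surface, it has one at every point of finite type.
\end{cor}

The result is pointwise in $x_0$, and we do not claim that the series $a^j$ converge. Corank three and higher remains untreated: the proof uses two-dimensional geometry in Sections \ref{s2} and \ref{s5}.

The paper is organized as follows. In Section \ref{s2} we resolve the weight by blow-ups. This replaces the missing dilation by two polynomials $f_1,f_2$, such that the relevant region is $|f|\le Rh^{1/2}$ in the degenerate variables. In Section \ref{s3} we show that restricting to this region changes $K_h$ by a factor $1+O(R^{-\infty})$. In Section \ref{s4} we identify the local Bergman spaces with one fixed Hilbert space and expand the scalar product, losing only powers of $R$. The leading term is an operator $A_0+LB_0$. Section \ref{s5} contains the key estimate: this operator is invertible for all complex $L$ with $|L|\ge C\log R$. In Section \ref{s6} we let $R\to\infty$, which produces (\ref{symb}).

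Several ideas are borrowed. Blow-ups and Newton diagrams were used for finite type points in $\C^3$ in \cite{FS}. Lemma \ref{P} adapts the stratification argument of Diederich--Forn\ae ss, Catlin and Sibony \cite{DF,Cat84,Sib}. Extending functions to the total space of a degenerating family is in the spirit of \cite{BL}. The Mellin transform treatment of fibre integrals is classical, see \cite{Bar}.

\section{A resolution of the weight}\label{s2}

We may assume that $x_0=0$, and that $n\ge2$, after multiplying by a Gaussian factor in one more variable if necessary. Put $\phi=2\Phi$. Choose linear coordinates $(z,y)\in\C^2\times\C^{n-2}$ in which the Levi form of $\phi$ at $0$ is the sum of $|y|^2$ and a form in $z$. Call a monomial \emph{pure} if it is holomorphic or antiholomorphic. Multiplying the elements of $H_\Phi$ by $e^{P/h}$, with $P$ a holomorphic polynomial, we remove all pure Taylor terms of $\phi$ of degree $\le T$. Then
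\begin{equation}\label{taylor}
\phi(z,y)=\phi^0(z)+2\re\big(\overline y\cdot\phi^1(z)\big)+\phi^2(z,y).
\end{equation}
Here $\phi^2$ is a quadratic form in $(y,\overline y)$ with coefficients smooth in $(z,y)$, and freezing the coefficients at the origin gives $|y|^2$. By the implicit function theorem, a polynomial shear $y\mapsto y+O(|z|^2)$ removes the holomorphic terms of degree $<T$ from $\phi^1$. Thus $\phi^1$ has no pure terms of degree $<T$.

Call a real homogeneous polynomial on $\C$ \emph{admissible} if it is subharmonic and not harmonic. Its Laplacian has positive mean on circles, hence so has the polynomial itself. In particular its degree is even.

\begin{lem}\label{curves}
Let $\gamma:(\C,0)\to(\C^2,0)$ be a nonconstant holomorphic germ. The lowest Taylor term of $\phi^0\circ\gamma$ is admissible, of degree $2m\le T\ord\gamma$, and $\ord(\phi^1\circ\gamma)>m$.
\end{lem}

\begin{proof}
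The pure terms of $\phi^0\circ\gamma$ have degree $>T\ord\gamma$. By (\ref{type}), the lowest term has degree $\le T\ord\gamma$, so it is not harmonic. It is subharmonic, being a limit of rescalings.

Suppose that the lowest term $P^1$ of $\phi^1\circ\gamma$ has degree $j\le m$. Then $P^1$ contains no pure monomial. The limit of $\epsilon^{-2j}\phi(\gamma(\epsilon s),\epsilon^jy)$ as $\epsilon\to0$ is psh, of the form $|y|^2+2\re(\overline y\cdot P^1(s))+P^0(s)$. Its Laplacian in $s$ is nonnegative for all $y$. Hence $\Delta P^1=0$, a contradiction.
\end{proof}

Let $\pi:Y\to\C^2$ be a nonempty finite composition of point blow-ups over $0$. We view functions of $z$ as functions on $Y$. The divisor $E=\pi^{-1}(0)=\bigcup E_i$ is a tree of spheres, and we call its double points \emph{corners}. Apply Lemma \ref{curves} to generic curves transversal to $E_i$. We see that $\phi^0$ vanishes along $E_i$ to an even order $2m_i\le T\ord_{E_i}(z)$, and that $\phi^1$ vanishes to order $>m_i$. Set $D=\sum m_iE_i$.

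Near a point $o\in E$ we use coordinates $x=(x_1,x_2)$ centered at $o$, in which $D$ is the divisor of $x^\mu=x_1^{\mu_1}x_2^{\mu_2}$. Here $\mu_1>0$, and $\mu_2=0$ unless $o$ is a corner. Taylor's formula gives
\begin{equation}\label{polar}
\phi^0=|x^\mu|^2B,\qquad\phi^1=|x^\mu|B',
\end{equation}
where $B,B'$ are smooth functions of $|x_j|\ge0$ and $\arg x_j$, and $B'$ vanishes over $E$. The leading parts
$$
\phi^\flat(x)=\lim_{\epsilon\to0^+}\epsilon^{-2\mu_1}\phi^0(\epsilon x_1,x_2)
$$
define a psh function $\phi_i$ on the normal bundle $N_i$ of $E_i$. It involves only a Taylor polynomial of $\phi^0$. It is therefore a real polynomial in the standard affine charts of the blow-up which created $E_i$.

\begin{prop}\label{resol}
We have $D\cdot E_i\le0$ for all $i$. Moreover, $\pi$ can be chosen so that $\ord_o\phi^0=2(\mu_1+\mu_2)$ at every $o\in E$.
\end{prop}

\begin{proof}
The mean of $\phi_i$ over the circles in the fibres is psh, of the form $|x_1|^{2m_i}c(x_2)$ with $0\le c\not\equiv0$. Hence $\log c$ is subharmonic, and it defines a semipositive singular metric on $N_i^{-m_i}$. At a corner with $E_j$ we have $c=O(|x_2|^{2m_j})$, so the curvature has mass at least $m_j$ there. Thus $-m_iE_i^2\ge\sum m_j$, summed over the neighbours of $E_i$. This is the first claim.

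Let $D_0=\sum\ord_{E_i}(z)E_i$. It is the total transform of the first exceptional curve, along which $\phi^0$ has order $\le T$. Since $D\le\frac T2D_0$, the first claim gives
$$
-D^2\le-\tfrac T2D\cdot D_0\le T^2/4.
$$
If $\ord_o\phi^0>2(\mu_1+\mu_2)$, blow up $o$. The new divisor $D$ is the pull-back of the old one plus a positive integer multiple of the new curve. So $-D^2$ increases by at least $1$, and the process stops.
\end{proof}

Fix such a $\pi$. Let $P_o$ be the lowest Taylor term of $\phi^0$ at $o$, and let $d_o=\gcd(\mu_1,\mu_2)$. Then
\begin{equation}\label{Po}
P_o=Q_o(x^{\mu/d_o}),\qquad\phi^\flat=P_o+O(|x^\mu|^2|x_2|),
\end{equation}
with $Q_o$ admissible of degree $2d_o$. Indeed, $P_o$ is psh and homogeneous of degree $2\mu_j$ in $x_j$. At a corner it is bounded, hence constant, on each curve $\{x^{\mu/d_o}=c\}\simeq\C^*$, $c\neq 0$. So it is a polynomial in $x^{\mu/d_o}$ and its conjugate. Admissibility follows from Lemma \ref{curves} for the curve $x_1=x_2$.

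By a theorem of Zariski and Lipman \cite[Theorem 12.1]{Lip}, a line bundle on $Y$ of nonnegative degree on every $E_i$ is generated along $E$ by its sections over a neighbourhood of $E$. Thus $\mathcal O(-D)$ is generated along $E$ by finitely many polynomials in $z$. As $E$ is a curve, two generic linear combinations $f_1,f_2$ suffice. With $f=(f_1,f_2)$, we have near $E$, for some $c>0$,
$$
|f|\asymp|x^\mu|,\qquad|f|\le C|z|\le C'|f|^c.
$$
The map $\zeta=f_2/f_1$ is holomorphic near $E$, with values in $\mathbf P^1$. Let $S$ be a nonempty finite set containing its values at the corners and its critical values on each $E_i$. This includes the value on any $E_i$ where $\zeta$ is constant. After a linear change of $f$, we may assume that $S\subset\{|\zeta|<1\}$. We write $Z$ for the connected components of $E\cap\zeta^{-1}(S)$, and $\zeta_Z$ for the value of $\zeta$ on $Z$. Near each $Z$, the function $f_1$ generates $\mathcal O(-D)$.

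\begin{lem}\label{Z}
For each $Z$ there are an integer $d\geq 1$, a holomorphic function $\omega$ near $Z$ with $\omega^d=f_1$, and an admissible polynomial $Q$ of degree $2d$, with the following property. In coordinates centered at $o\in Z$ with $f_1=x^\mu$, we have $P_o=Q(\omega)$. If $\{x_1=0\}\subset Z$, then also $\phi^\flat=Q(\omega)$.
\end{lem}

\begin{proof}
If $Z$ is a point, this is (\ref{Po}). Suppose that $E_i\subset Z$. The leading part of $f_1$ is a regular function on $N_i$, and $\phi_i$ is bounded on each of its nonzero level curves. These curves are algebraic, so the subharmonic function $\phi_i$ is locally constant on them. In a chart where $E_i=\{x_1=0\}$, it follows that $\phi^\flat$ depends on $x^{\mu/d_o}$ only. Letting $x_2\to0$ in (\ref{Po}) gives $\phi^\flat=P_o$.

Consequently $P_{o'}=P_o$ near $o'$, for $o'\in Z$ close to $o$. Each $P_o$ is a linear combination of terms $f_1^\beta\overline{f_1}{}^{2-\beta}$ with $\beta\in d_o^{-1}\Z$. The set of exponents which occur is locally constant on $Z$. It therefore lies in $d^{-1}\Z$, where $d=\gcd_{o\in Z}d_o$. Since $Z$ is simply connected, the local $d$-th roots of $f_1$ extend to a root $\omega$ near $Z$. Then $P_o$ is a polynomial in $\omega,\overline\omega$ whose coefficients do not depend on $o$.
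\end{proof}

Cover $E$ by finitely many small polydisc charts of two kinds:
\begin{itemize}
\item charts centered on some $Z$, where $f_1=x^\mu$ and $|\zeta|<1$;
\item charts with closure away from $\zeta^{-1}(S)$, where $f_1=x_1^{\mu_1}$ and $x_2=\zeta-\mathrm{const}$, or the same with $f_1,f_2$ interchanged.
\end{itemize}
We arrange that each corner is the center of one chart and lies in the closure of no other.

Suppose that $\zeta$ is nonconstant on $E_i$. The leading part $f^{(i)}$ of $f$ is then a local biholomorphism on the set $W_i\subset N_i$ of nonzero vectors over $E_i\setminus\zeta^{-1}(S)$. Near $E_i\setminus\zeta^{-1}(S)$, let $\nu$ be the map from $Y$ to $N_i$ which is the identity in coordinates of the second kind. It is well defined, and $f^{(i)}\circ\nu=f$.

Let $q=\prod m_i$. For $\tau\in\C^*$ we set
$$
w=\frac{f}{\tau^q},\qquad s=\frac{\omega}{\tau^{q/d}},\qquad\ell(w)=\prod_{\zeta_0\in S}(w_2-\zeta_0w_1),\qquad\delta=\frac{|\ell(w)|}{|w|^{|S|}}.
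$$
Note that $\delta\asymp\operatorname{dist}(\zeta,S)$. When $\tau>0$ we always take $h=\tau^{2q}$. We have three approximations of $\phi^0/h$, each of them psh in $(z,\tau)$:
$$
\psi_{\rm ch}=\phi^\flat(\tau^{-q/\mu_1}x_1,x_2),\qquad Q(s),\qquad\psi_{\rm reg}=\phi_i(\tau^{-q/m_i}\nu(z)).
$$
In a corner chart we use $\psi_{\rm ch}$ where $|x_1|\le|x_2|$, and we interchange the indices elsewhere.

\begin{lem}\label{comp}
There are $C,c>0$ such that, for small $|z|$ and $0<r<1/2$,
\begin{align*}
|\phi^0/h-\psi_{\rm ch}|&\le C|w|^2|z|^c&&\text{if }\tau>0,\\
|Q(s)-\psi_{\rm ch}|&\le C|w|^2(\delta+|z|)^c&&\text{near }Z,\\
|\psi_{\rm reg}-\psi_{\rm ch}|&\le C|w|^2r^{-C}|z|^c&&\text{if }\delta>r,\ |z|<r^C.
\end{align*}
In particular, $\nu$ is defined on the last region.
\end{lem}

\begin{proof}
With our convention, $|x_1|\le C|z|^c$. So the first estimate follows from (\ref{polar}). In charts of the second kind, $\delta$ is bounded below and $\psi_{\rm reg}=\psi_{\rm ch}$, so there is nothing more to prove.

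Consider a chart of the first kind. If $\{x_1=0\}\subset Z$, then $\psi_{\rm ch}=Q(s)$. Also $\delta\le C|x_1|$, so the last region is empty for $C$ large. Otherwise $\zeta(0,x_2)-\zeta_Z$ vanishes to a finite order $j$. Then $|x_2|^j\le C(\delta+|x_1|)$, and (\ref{Po}) gives the second estimate. In the last region we have $|x_2|\ge r/C$, while $|x_1|$ is at most a high power of $r$. The implicit function theorem then solves $f^{(i)}(\nu)=f(x)$, with
$$
\nu=\big(x_1(1+O(r^{-C}|x_1|)),\ x_2+O(r^{-C}|x_1|)\big).
$$
This yields the third estimate.
\end{proof}

Finally, put $t=y/\tau^q$. From (\ref{taylor}) and (\ref{polar}) we get, for $\tau>0$,
\begin{equation}\label{split}
\phi/h=\phi^0/h+|t|^2+O\big((|w|^2+|t|^2)(|z|^c+|y|)\big).
\end{equation}

\section{Localization of the Bergman kernel}\label{s3}

We use H\"ormander's estimate in the following form \cite{Ho65,Dem,Bl}. Let $\psi$ be psh on a pseudoconvex open set, and let $\alpha$ be a $\db$-closed $(0,1)$-form with $i\overline\alpha\wedge\alpha\le H\dd\psi$, where $H\geq 0$ is locally bounded. Then there is a function $G$ with
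\begin{equation}\label{hor}
\db G=\alpha,\qquad\int|G|^2e^{-\psi}\le\int He^{-\psi}.
\end{equation}
To apply it we need bounded perturbations of $\phi/h$ with large Levi form. We first construct them on the models $W_i$.

\begin{lem}\label{P}
Let $\varphi$ be a psh function on a complex surface $W$, which is a real polynomial in the charts of some atlas. Assume that $\varphi$ is not harmonic on any germ of a complex curve. Given a compact set $K$, a real $\vartheta\in C^\infty(W)$ and $\epsilon>0$, there are $A\geq 0$ and a smooth $b$ such that $|b|\le\epsilon$ and $A\varphi+\vartheta+b$ is psh near $K$.
\end{lem}

\begin{proof}
Fix a positive $(1,1)$-form $\beta$. Call a compact set \emph{regular} if for every $M$ there are $A\geq 0$ and a smooth $b$ with $|b|\le1$ and $\dd(A\varphi+b)\ge M\beta$ at all of its points. By scaling, $b$ can then be taken as small as we like. It suffices to show that every compact set is regular.

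We claim that $K$ is regular if a compact $K_1\subset K$ is regular and each point of $K\setminus K_1$ has a regular neighbourhood in $K$. Choose $A_1,b_1$ which give the lower bound $(M+1)\beta$ on a neighbourhood $O$ of $K_1$. After a cutoff, $|b_1|\le1/2$ on $K$. Choose finitely many cutoffs $\chi_j$ with $K\cap\operatorname{supp}\chi_j$ regular and $\sum\chi_j^2\ge1$ on $K\setminus O$. Take $A_j',b_j'$ for these sets, with a constant $M'$. Completing the square, we get on $K$
$$
\dd\big(3A_j'\varphi+\chi_j^2e^{b_j'}\big)\ge(M'\chi_j^2/3-C)\beta,
$$
with $C$ independent of $M'$. Then $b=b_1+\epsilon'\sum\chi_j^2e^{b_j'}$ works, if $\epsilon'$ is small and then $M'$ is large. This proves the claim.

We may thus take $K$ semialgebraic in a chart, and argue by induction on its dimension. Outside a closed semialgebraic subset of lower dimension, $K$ is a manifold $\Sigma$, with local defining functions $\rho_j$. Suppose that at some point there is a function $\rho$ vanishing on $\Sigma$ such that $\dd(\varphi+\rho)>0$ on the complex tangent space of $\Sigma$. Then $\dd(\varphi+\rho+C\sum\rho_j^2)>0$ near that point for $C$ large. Taking large multiples, we see that the point has a regular neighbourhood in $\Sigma$.

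The remaining points form a semialgebraic set, which is empty if $\dim\Sigma\le1$. Suppose that it has interior in $\Sigma$. On some open piece we then have one of the following.
\begin{itemize}
\item $\dim\Sigma=2$: $\Sigma$ is a complex curve on which $\dd\varphi=0$.
\item $\dim\Sigma=3$: $\Sigma$ is Levi flat, and $\dd\varphi=0$ on its leaves.
\item $\dim\Sigma=4$: the closed form $\dd\varphi$ has constant rank $\le1$, and its kernel is integrable.
\end{itemize}
Each case contradicts the hypothesis. So the closure of the remaining points has lower dimension, and the claim completes the induction.
\end{proof}

\begin{lem}\label{nocurve}
The function $\phi_i$ is not harmonic on any germ of a complex curve in $W_i$.
\end{lem}

\begin{proof}
Suppose that it is harmonic on a germ through $\xi_0$. Let $\Psi$ be the polarization of the polynomial $\phi_i$ in an affine chart. On the germ,
$$
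\Psi(\xi,\overline{\xi'})-\Psi(\xi,\overline{\xi_0})-\Psi(\xi_0,\overline{\xi'})+\Psi(\xi_0,\overline{\xi_0})=0.
$$
This identity persists on the Zariski closure. Hence there is an irreducible algebraic curve in $N_i$, meeting $W_i$, on which $\phi_i$ is the real part of a rational function. The map $f^{(i)}$ is nonconstant on this curve, so it has a pole at some point of the smooth completion. On small circles around that point, the real part of a rational function has constant mean. But by (\ref{Po}), applied at the limiting base point in $E_i$, the mean of $\phi_i$ tends to $+\infty$.
\end{proof}

Set $\varrho=(|w|^2+|t|^2)^{1/2}$. All sets defined in terms of $w,t$ are understood to lie in a fixed small ball around $0$.

\begin{prop}\label{bump}
For every $M$ there is $A$ such that, for small $\tau>0$, there is a psh function $\Theta$ on $\{\varrho<2\}$ with $|\Theta-(A\phi/h-M\varrho^2)|\le1$.
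\end{prop}

\begin{proof}
By (\ref{split}) it suffices to treat the variables $z$, with error $1/2$, and then to add $(A-M)|t|^2$. Call an open subset $O$ of the ball $\{|w|<2\}$ \emph{$\epsilon$-tame} if there is $A$ such that, for small $\tau$, the function $A\phi^0/h-M|w|^2$ is within $\epsilon$ of a psh function on $\{z;\,w\in O\}$. Since $\phi^0$ is psh, $A$ can always be increased.

Let $\rho$ be $\log|\ell(w)|$ or $\log|w|$. Suppose that $O\cap\{\rho<c_0\}$ is $\epsilon$-tame for some $c_0$, and that $O\cap\{\rho>c\}$ is $\epsilon$-tame for every $c$. Then $O$ is $5\epsilon$-tame. Indeed, choose $\alpha>0$ with $\alpha|\rho|\le\epsilon$ on $O\cap\{\rho\ge c_0-1\}$. Then choose $c<c_0-2$ with $\alpha(c+1)\le-7\epsilon$. If $\Theta_1,\Theta_2$ are the two approximations, for a common $A$, take
$$
\max(\Theta_1-4\epsilon,\ \Theta_2+\alpha\rho),
$$
each entry being used where it is defined. The first entry dominates for $c<\rho<c+1$ and the second for $c_0-1<\rho<c_0$, so the result is psh.

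Apply this first to $O=\{r_1<|w|<2\}$, $r_1>0$, and $\rho=\log|\ell|$. On $O\cap\{\rho>c\}$, Lemmas \ref{P} and \ref{nocurve} give a psh function $A\phi_i-M|f^{(i)}|^2+b$ on the corresponding compact subset of $W_i$. We compose it with $\tau^{-q/m_i}\nu$ and use Lemma \ref{comp}.

Near $Z$, apply Lemma \ref{P} to $Q(s)+|s'|^2$ and restrict to $s'=0$. This gives a small $b$ such that $AQ(s)-M(1+|\zeta_Z|^2)|s|^{2d}+b(s)$ is subharmonic for $|s|^d\le2$. By Lemma \ref{comp}, it is an approximation as required where $\delta$ is small enough. This covers $O\cap\{\rho<c_0\}$ for some $c_0$.

Thus $\{r_1<|w|<2\}$ is $5\epsilon$-tame for all $r_1>0$. A small ball around $w=0$ is $5\epsilon$-tame as well, with $A=0$ and $\Theta=0$. A second application, with $\rho=\log|w|$, shows that the whole ball is $25\epsilon$-tame.
\end{proof}

For $R\ge2$, let $K_{h,R}$ be the analogue of $K_h(0)$ for the set
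$$
U_R=\{|w_1|<R,\ |w_2|<R,\ |t|<R\}.
$$

\begin{prop}\label{loc}
For every $N$, if $R$ is large enough and $R\tau^q$ is small enough, then
$$
K_h(0)\le K_{h,R}\le(1+C_NR^{-N})K_h(0).
$$
\end{prop}

\begin{proof}
The first inequality is clear. Let $N\ge2n$ and $M\geq 1$. Suppose that $\lambda$ is large and $\lambda\tau^q$ is small, depending on $N,M$. Apply Proposition \ref{bump} with $\lambda^{1/q}\tau$ in place of $\tau$, and with a large $M'$ in place of $M$. Adding $(1-A\lambda^{-2})\phi/h$, we get a psh function $\Theta$ on $\{\varrho<2\lambda\}$ which is within $1$ of $\phi/h-M'(\varrho/\lambda)^2$.

Let $\vartheta$ be a fixed smooth function of $\varrho/\lambda$, equal to $2$ on $[1.3,1.7]$ and to $-2$ outside $[1.1,1.9]$. Let $\theta$ be smooth, with $\theta(\sigma)=\log\sigma$ for $\sigma\le1.4$ and $\theta$ constant for $\sigma\ge1.6$. Set
$$
\psi_\lambda=\max\big(0,\ \Theta-\phi/h+M'(\varrho/\lambda)^2+\vartheta\big)+N\theta(\varrho/\lambda),
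$$
extended by a constant to the rest of $\Omega$. For $M'$ large, $\phi/h+\psi_\lambda$ is psh on $\Omega$, and its Levi form is at least $M\dd(\varrho/\lambda)^2$ for $1.4\le\varrho/\lambda\le1.6$. Moreover,
$$
e^{\psi_\lambda}\asymp\min(1,\varrho/\lambda)^N,
$$
with constants independent of $M$.

Let $g$ be the holomorphic function on $U_R$ of least norm with $g(0)=1$. It is orthogonal to the holomorphic functions vanishing at $0$. Put
$$
I(\lambda)=\int_{U_R}\min(1,\varrho/\lambda)^N|g|^2e^{-\phi/h}.
$$
Let $2\lambda\le R$. Let $0\le\chi\le1$ be a fixed cutoff function of $\varrho/\lambda$, equal to $1$ below $1.4$ and to $0$ above $1.6$. By (\ref{hor}), we can solve $\db G=g\db\chi$ on $\Omega$ with
\begin{equation}\label{G}
\int|G|^2e^{-\phi/h-\psi_\lambda}\le C_NM^{-1}I(\lambda).
\end{equation}
Since $N\ge2n$, we have $G(0)=0$. Hence $(1-\chi)g+G$ is orthogonal to $g$, and the Cauchy--Schwarz inequality gives
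$$
\int_{U_R\cap\{\varrho>2\lambda\}}|g|^2e^{-\phi/h}\le|(G,g)|\le C_NM^{-1/2}I(\lambda).
$$
The region $\varrho\le2\lambda$ contributes at most $2^{-N}I(\lambda)$ to $I(4\lambda)$. For $M$ large we conclude that $I(4\lambda)\le2^{1-N}I(\lambda)$. Iteration gives $I(R/2)\le C_NR^{-(N-1)/2}\|g\|^2$.

Now take $\lambda=R/2$. The function $\chi g-G$ belongs to $H_\Phi(\Omega)$ and equals $1$ at $0$. By (\ref{G}), its norm is at most $(1+C_NR^{-(N-1)/4})\|g\|$. Since $N$ is arbitrary, the proof is complete.
\end{proof}

\section{The scalar product on a fixed Hilbert space}\label{s4}

From now on $R\ge2$. We write $R^*$ for a power of $R$ whose exponent is independent of $R$ and $\tau$, but may depend on the order of an expansion. We put $r=R^{-C_1}$ and $\rho=R^{-C_2}$, where $C_1$ is large and $C_2$ is large compared with $C_1$.

We use $t$ in place of $y$ as a variable. Then $U_R$ becomes
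$$
X_\tau=\{(z,t);\ |w_1|,|w_2|,|t|<R\},
$$
with the weight $\varphi_\tau(z,t)=\phi(z,\tau^qt)/h$ for $\tau>0$. Let $H_\tau$ be the space of holomorphic functions in $L^2(X_\tau,e^{-\varphi_\tau})$, with norm $\|\cdot\|_\tau$. Its Bergman kernel at $0$ is $h^{n-2}K_{h,R}$. The total space
$$
\cX=\{(z,t,\tau);\ 0<|\tau|<\rho,\ (z,t)\in X_\tau\}
$$
is a bounded pseudoconvex open set. On it, $|z|\le C(R\rho^q)^c$.

\begin{lem}\label{weight}
There is a psh function $\psi$ on $\cX$ such that $\psi=\psi_{\rm ch}+|t|^2+O(\log R)$ in every chart. In particular, $\psi=\varphi_\tau+O(\log R)$ for $\tau>0$.
\end{lem}

\begin{proof}
By Lemma \ref{comp} and the choice of $r,\rho$, we have $|Q(s)-\psi_{\rm ch}|\le1/2$ for $\delta<20r$, and $|\psi_{\rm reg}-\psi_{\rm ch}|\le1/2$ for $\delta>r/20$. Consider
$$
\max\big(\psi_{\rm reg}+\log|\ell(w)|,\ Q(s)+\log(r|w|^{|S|})\big),
$$
each entry being used on the region just indicated. The two entries differ by $\log(\delta/r)$, up to an error of at most $1$. So this defines a psh function off $z=0$, equal to $\psi_{\rm ch}+|S|\log|w|+O(\log R)$. On $\{|w|<1\}$, take its maximum with $-C\log R$ for $C$ large. Then add $|t|^2$. The last assertion follows from (\ref{split}) and Lemma \ref{comp}.
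\end{proof}

Let $\cH$ be the space of holomorphic functions in $L^2(\cX,e^{-\psi})$. Write $F_\tau$ for the restriction of $F\in\cH$ to $X_\tau$. We identify $F$ with the $2$-form $F\,dz_1\wedge dz_2$, depending on the parameters $t,\tau$, and we pull this form back to $Y$. We cover $\cX$ by finitely many cells of two types.

\medskip\noindent
\emph{Product cells.} These come from the charts without a corner, and from the parts $|x_2|>cr$ of the corner charts (or $|x_1|>cr$, with the indices interchanged). Here $c>0$ is small and fixed. Put $x_1=\tau^{q/\mu_1}\xi$, and write the form as $\widehat F\,d\xi\wedge dx_2$. By our choice of charts, the cell is the product of $\{0<|\tau|<\rho\}$ and a set of points $(\xi,x_2,t)$ which does not depend on $\tau$. On it, $|\xi|\le R^*$ and
$$
\psi=\phi^\flat(\xi,x_2)+|t|^2+O(\log R).
$$
So for almost every $(\xi,x_2,t)$, the function $\widehat F$ is square integrable in $\tau$ and extends holomorphically to $\tau=0$.

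\medskip\noindent
\emph{Necks.} These are the sets $|x_1|,|x_2|<r$ at the corners $o$. Put $k=\mu_1\mu_2$, and pass to the $k$-fold cover $x=(u^{\mu_2},v^{\mu_1})$, where $|u|<r_1=r^{1/\mu_2}$ and $|v|<r_2=r^{1/\mu_1}$. Define $\eta$ by $uv=\tau^{q/k}\eta$. Then $w_1=\eta^k$ and $s=\epsilon_o\eta^{k/d}$, with $\epsilon_o$ a root of unity. On the neck, $\psi=Q(s)+|t|^2+O(\log R)$. We set
$$
dm_o=e^{-Q(s)-|t|^2}dV(\eta)dV(t),\qquad|\eta|^k<R,\ |t|<R.
$$
For fixed $(\eta,t,\tau)$, the variable $u$ ranges over an annulus. Its logarithmic length is
$$
\Lambda=\log\frac{r_1r_2}{|\tau^{q/k}\eta|}\ge1+\log^+\frac1{|\eta|}.
$$
Write the form as $\widehat F\,\frac{du}u\wedge d\eta$, and split the Laurent series in $u$ as
$$
\widehat F=F^o(\eta,t,\tau)+F^+(u,\eta,t,\tau)+F^-(v,\eta,t,\tau).
$$
Here $F^+$ contains the positive powers of $u$, and $F^-$ the positive powers of $v$. By orthogonality, the integral of $|\widehat F|^2|u|^{-2}$ over the annulus is comparable to
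\begin{equation}\label{laurent}
\Lambda|F^o|^2+\int_{|u|<r_1}\frac{|F^+|^2}{|u|^2}\,dV(u)+\int_{|v|<r_2}\frac{|F^-|^2}{|v|^2}\,dV(v).
\end{equation}
Hence $F^o$ and $F^\pm$ also extend holomorphically to $\tau=0$.

\medskip
These extensions exist as soon as $F$ is holomorphic on $\cX$ and square integrable near $\tau=0$. The circle means in $\tau$ of $|\widehat F|^2$ in a product cell, and of $|F^o|^2,|F^\pm|^2$ in a neck, increase with $|\tau|$. For all such $F$ we therefore have
\begin{equation}\label{max}
\|F\|_\cH^2\le R^*\int_{\cX\cap\{|\tau|>\rho/2\}}|F|^2e^{-\psi}.
\end{equation}

\begin{prop}\label{gram}
Let $\cG_\tau(F)=\|F_\tau\|_\tau^2$ and $L=\log(1/h)$. There are Hermitian forms $A_j,B_j$ on $\cH$, of norm $O(R^*)$, such that for every $J$ and $0<\tau<\rho/2$,
\begin{equation}\label{gramexp}
\cG_\tau=\sum_{j=0}^J\tau^j(A_j+LB_j)+O(R^*\tau^{J+1/2})
\end{equation}
in norm. Moreover, with constants $c_o>0$,
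\begin{equation}\label{B0}
B_0(F)=\sum_{\text{corners }o}c_o\int|F^o(\eta,t,0)|^2\,dm_o.
\end{equation}
\end{prop}

\begin{proof}
Take a fixed partition of unity on $Y$ subordinate to the charts. At each corner, split off a cutoff function of $x/r$ which equals $1$ near $0$ and is supported in $|u|<r_1/2$, $|v|<r_2/2$. Each resulting cutoff $\chi$ is supported in a cell, and its derivatives are $O(R^*)$.

In a product cell, (\ref{taylor}) and (\ref{polar}) show that $\chi\exp(\phi^\flat(\xi,x_2)+|t|^2-\varphi_\tau)$ is smooth in $\tau\in[0,\rho/2]$. It is bounded, and its $\tau$-derivatives are $O(R^*)$. The $\tau$-derivatives of $\widehat F$ are controlled by Cauchy's inequalities on $|\tau|<\rho$. Taylor's formula gives a contribution of the form (\ref{gramexp}), with no logarithms.

In a neck, fix $(\eta,t)$. Let $\mathfrak n(\eta,t)$ be the integral of (\ref{laurent}) over $|\tau|<\rho$, so that $\int\mathfrak n\,dm_o\le R^*\|F\|^2_\cH$. We treat $\sigma_1=|u|$, $\sigma_2=|v|$ and $\tau$ as independent variables, keeping the relation $\arg u+\arg v=\arg\eta$. We have $\phi^0/h=|\eta|^{2k}B$ and $\phi^1/\tau^q=|\eta|^kB'$. Hence $\varphi_\tau-Q(s)-|t|^2$ is a smooth bounded function of these variables, with derivatives $O(R^*)$, and it vanishes at $\sigma_1=\sigma_2=\tau=0$. Set
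$$
a(\sigma_1,\sigma_2,\tau)=\frac1k\int_0^{2\pi}|F^o+F^++F^-|^2\,\chi\,e^{Q(s)+|t|^2-\varphi_\tau}\,d\arg u.
$$
By Cauchy's inequalities, all derivatives of $a$ are $O(R^*\mathfrak n)$. Only $F^o$ contributes to $a(0,0,\tau)$. So by (\ref{laurent}), this function and its $\tau$-derivatives satisfy the better bound
\begin{equation}\label{better}
O\big(R^*\mathfrak n/(1+\log^+(1/|\eta|))\big).
\end{equation}
The contribution of the neck is the integral against $dm_o$ of
$$
\mathcal I(\sigma)=\int_0^\infty a(\sigma_1,\sigma/\sigma_1,\tau)\frac{d\sigma_1}{\sigma_1},\qquad\sigma=\tau^{q/k}|\eta|.
$$
For fixed $\tau$, the Mellin transform of $\mathcal I$ is
$$
\iint a\,(\sigma_1\sigma_2)^{\varsigma-1}d\sigma_1d\sigma_2=\frac{\iint(\partial_{\sigma_1}\partial_{\sigma_2})^{J+1}a\ (\sigma_1\sigma_2)^{\varsigma+J}d\sigma_1d\sigma_2}{\varsigma^2(\varsigma+1)^2\cdots(\varsigma+J)^2}.
$$
Moving the inversion contour to $\re\varsigma=-J-1/2$ gives
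$$
\mathcal I=\sum_{j=0}^J\sigma^j\big(\alpha_j(\tau)+\beta_j(\tau)\log(1/\sigma)\big)+O(R^*\mathfrak n\,\sigma^{J+1/2}).
$$
Here $\beta_0=a(0,0,\tau)$, and $\alpha_j,\beta_j$ are smooth with derivatives $O(R^*\mathfrak n)$. Now $\log(1/\sigma)=L/(2k)-\log|\eta|$. Near $\eta=0$, the factor $\log|\eta|$ is absorbed by $|\eta|^j$ if $j\ge1$, and by (\ref{better}) if $j=0$. Expanding in $\tau$ and integrating, we obtain (\ref{gramexp}) and (\ref{B0}).
\end{proof}

By (\ref{max}), we have $\|F\|\le R^*\|\tau F\|$ on $\cH$. So $\tau\cH$ is closed. Let $\cV$ be its orthogonal complement.

\begin{prop}\label{iso}
For $0<\tau_0<1/R^*$, restriction $\cV\to H_{\tau_0}$ is bijective, and $\|V\|_\cH\le R^*\|V_{\tau_0}\|_{\tau_0}$ for $V\in\cV$.
\end{prop}

\begin{proof}
The Ohsawa--Takegoshi theorem \cite{OT} extends holomorphic functions from a hyperplane section of a bounded pseudoconvex set, for any psh weight, with an $L^2$ bound depending only on the diameter and the dimension. By Lemma \ref{weight}, every $g\in H_{\tau_0}$ thus extends to some $F\in\cH$ with $\|F\|\le R^*\|g\|_{\tau_0}$.

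Every element of $\cH$ decomposes as $F=\Pi F+\tau\,\mathcal SF$, where $\Pi$ is the orthogonal projection onto $\cV$ and $\|\mathcal S\|\le R^*$. Restriction is continuous by Proposition \ref{gram}. Iterating the decomposition, we find that
$$
V=\sum_{j\ge0}\tau_0^j\,\Pi\mathcal S^jF\in\cV
$$
satisfies $V_{\tau_0}=g$ and $\|V\|\le2\|F\|$.

For injectivity, suppose that $V\in\cV$ and $V_{\tau_0}=0$. By (\ref{max}), $F=V/(\tau-\tau_0)$ belongs to $\cH$. Since $V\perp\tau F$, we get $\|\tau F\|\le\tau_0\|F\|\le\tau_0R^*\|\tau F\|$. Hence $F=0$.
\end{proof}

\section{A spectral gap for the logarithmic term}\label{s5}

We now restrict all Hermitian forms to $\cV$ and identify them with operators.

\begin{prop}\label{gap}
There is $C_3$, independent of $R$, such that $A_0+LB_0$ is invertible for all $L\in\C$ with $|L|\ge C_3\log R$. The inverse has norm at most $R^*$.
\end{prop}

\begin{proof}
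Let $L_0=\Gamma\log R$, with $\Gamma$ a large constant, and let $\tau_0$ be the corresponding value of $\tau$. By Propositions \ref{gram} and \ref{iso}, the form $P_0=A_0+L_0B_0$ is within a factor $2$ of $\cG_{\tau_0}$, and $1/R^*\le P_0\le R^*$. We shall prove that for every $V\in\cV$ there is $V'\in\cV$ with
\begin{equation}\label{claim}
P_0(V')\le CL_0B_0(V),\qquad B_0(V-V')\le\tfrac14B_0(V).
\end{equation}

Let us first see that this suffices. Iterating, we find $V''$ with $V-V''\in\ker B_0$ and $P_0(V'')\le4CL_0B_0(V)$. So the nonnegative operator $\mathcal B$ which represents $B_0$ in the scalar product $P_0$ has its spectrum in $\{0\}\cup[(4CL_0)^{-1},\infty)$. In that scalar product, $A_0+LB_0$ is represented by $1+(L-L_0)\mathcal B$. This has an inverse of norm $\le1$ when $|L-L_0|\ge8CL_0$.

\medskip\noindent
\emph{Step 1: residues.} Fix $Z$. For $0<\lambda\in q^{-1}\Z$, let $\mathcal F_\lambda$ be the space of holomorphic $2$-forms near $Z$ which vanish along each $E_i$ to order $\ge\lambda m_i-1$. On the cover of a neck, $\alpha\in\mathcal F_\lambda$ has an expansion
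$$
\alpha=\sum_{i,j\ge k\lambda}\alpha^{ij}u^iv^j\,\frac{du}u\wedge\frac{dv}v.
$$
Put $\res_o\alpha=\alpha^{k\lambda,k\lambda}$ if $k\lambda\in\Z$, and $\res_o\alpha=0$ otherwise. The vectors $(\res_o\alpha)_o$, indexed by the corners of $Z$, form a finite dimensional space $\mathcal R_\lambda$. Multiplication by $\omega$ is a bijection $\mathcal F_\lambda\to\mathcal F_{\lambda+1/d}$, and it multiplies $\res_o$ by $\epsilon_o$.

Choose finitely many forms $\alpha_l\in\mathcal F_{\lambda_l}$, with $0<\lambda_l\le1/d$. We require that, for each $\lambda$ in this range, the residue vectors of the $\alpha_l$ with $\lambda_l=\lambda$ form a basis of $\mathcal R_\lambda$. This choice is independent of $R$.

Expand $V=\sum_{\lambda\in q^{-1}\Z}V_\lambda(z,t)\tau^{-q\lambda}$ in a Laurent series. For fixed $R$ the weight $\psi$ is bounded, so each term is square integrable on $\cX$. For $\lambda>1/q$, integration in $\tau$ shows that $|V_\lambda|^2|f|^{-2(\lambda-1/q)}$ is integrable near $z=0$. Hence the order $j$ of the form $V_\lambda$ along $E_i$ satisfies $j+1>(\lambda-1/q)m_i$. As $m_i$ divides $q$, we get $V_\lambda\in\mathcal F_\lambda$. For $\lambda=1/q$ this is automatic.

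Since $\frac{du}u\wedge\frac{dv}v=\frac{du}u\wedge\frac{d\eta}\eta$, we have $V^o(\eta,t,0)=\sum_{\lambda>0}(\res_oV_\lambda)\eta^{k\lambda-1}$. Writing the residue vectors in our bases, we obtain functions $g_l(s,t)$, holomorphic for $|s|^d<R$ and $|t|<R$, such that
\begin{equation}\label{gl}
V^o(\eta,t,0)=\sum_lg_l(s,t)\,(\res_o\alpha_l)\,\eta^{k\lambda_l-1}\qquad\text{at all corners }o\in Z.
\end{equation}
The rotation $\eta\mapsto e^{2\pi id/k}\eta$ preserves $s$ and $dm_o$. Terms of (\ref{gl}) with different $\lambda_l$ transform by different characters, so they are orthogonal. For equal $\lambda_l$, the residue vectors are linearly independent. Consequently, with constants independent of $R$,
\begin{equation}\label{N}
B_0(V)\asymp\mathcal N:=\sum_Z\sum_l\int|g_l|^2|s|^{2d\lambda_l-2}e^{-Q(s)-|t|^2}\,dV(s)dV(t).
\end{equation}
The functions $g_l$ are holomorphic and $\lambda_l\ge1/q$. The mean value inequality in $s$ therefore shows that inserting a factor $\max(1,|s|^{-1/q})$ increases $\mathcal N$ by a bounded factor only.

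\medskip\noindent
\emph{Step 2: a function with almost the same residues.} In this step the constants are independent of $\Gamma$. On $X_{\tau_0}$, near $Z$, consider
$$
F_Z=\sum_lg_l(s,t)\,\tau_0^{-q\lambda_l}\alpha_l.
$$
Let $\chi$ be a cutoff function of $(\zeta-\zeta_Z)/r$, equal to $1$ for $|\zeta-\zeta_Z|\le r$ and to $0$ for $|\zeta-\zeta_Z|\ge2r$. We keep only the part of $\chi$ which lies near $Z$. On its support, $\varphi_{\tau_0}=Q(s)+|t|^2+O(1)$, by Lemma \ref{comp} and (\ref{split}). Also,
$$
|F_Z|^2\le C\sum_l|g_l|^2|s|^{2d\lambda_l}\,d\mathfrak v,
$$
where $d\mathfrak v$ is $|x_1x_2|^{-2}dV(x)$ in corner charts and $|x_1|^{-2}dV(x)$ in the others. The image of $d\mathfrak v$ under $s$ is at most $C(L_0+|\log|s||)|s|^{-2}dV(s)$. Thus
$$
\|\chi F_Z\|_{\tau_0}^2\le CL_0\mathcal N.
$$
On the support of $d\chi$ there is a better bound. There $|x_1|$ is at most a high power of $r$, so $|x_2|\asymp r^{1/j}$, where $j$ is the order of $\zeta(0,x_2)-\zeta_Z$. The image of $d\mathfrak v$ restricted to this set is therefore at most $C|s|^{-2}dV(s)$.

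We solve $\db G_Z=F_Z\db\chi$ by (\ref{hor}), on the pseudoconvex set $X_{\tau_0}\setminus\{f_1=0\}$, with the weight
$$
\varphi_{\tau_0}+\beta\log\big(|w_2-\zeta_Zw_1|^2+r^2|w_1|^2\big),\qquad\beta=\frac c{\log R}.
$$
The Levi form of the added term dominates $c'\beta\,i\partial\chi\wedge\db\chi$. The term itself equals $2\beta\log|w|+O(1)$, and it is bounded above. For small $c$, the remark after (\ref{N}) gives
\begin{equation}\label{GZ}
\|G_Z\|_{\tau_0}^2\le C(\log R)\,\mathcal N.
\end{equation}
The function $\sum_Z(\chi F_Z-G_Z)$ is holomorphic and square integrable, so it extends across $f_1=0$. By Proposition \ref{iso}, it equals $V'_{\tau_0}$ for some $V'\in\cV$, and $P_0(V')\le CL_0\mathcal N$. This is the first inequality in (\ref{claim}).

For the second, fix a corner $o\in Z$ and compare constant Laurent terms in $L^2(dm_o)$. There are three errors.

First, by Cauchy's inequality in $\tau$, the squared distance between $V'^o(\cdot,0)$ and $V'^o(\cdot,\tau_0)$ is at most $R^*\tau_0^2L_0\mathcal N$.

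Second, the constant Laurent term of $F_Z$ is (\ref{gl}), plus the contributions of the coefficients $\alpha_l^{ii}$ with $i>k\lambda_l$. For these, $i-k\lambda_l\ge k/q$, so they carry a factor $O(R^*\tau_0)$. Their squared norm is at most $R^*\tau_0^2\mathcal N$.

Third, on the smaller neck $|x_1|,|x_2|<cr$ we have $\chi=1$. There $F_Z-V'_{\tau_0}$ is holomorphic and equals the sum of the corrections estimated in (\ref{GZ}). The annuli of this neck have logarithmic length $\ge cL_0$ when $\Gamma$ is large. By (\ref{laurent}) and (\ref{GZ}), the constant Laurent term of $F_Z-V'_{\tau_0}$ has squared norm at most $C(\log R)\mathcal N/L_0$.

Altogether,
$$
B_0(V-V')\le\big(C/\Gamma+R^*\tau_0^2L_0\big)\mathcal N,\qquad\tau_0=R^{-\Gamma/2q}.
$$
By (\ref{N}), this proves (\ref{claim}) once $\Gamma$ is large enough.
\end{proof}

\section{End of the proof of Theorem \ref{main}}\label{s6}

Put $\mathcal K=\tau^2h^nK_h(0)$ and $\mathcal K_R=\tau^2h^nK_{h,R}$. The mean value inequality on a ball of radius $ch^{1/2}$ shows that $\mathcal K_R\le C$. Hence Proposition \ref{loc} gives, for every $N$,
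\begin{equation}\label{A}
|\mathcal K-\mathcal K_R|\le C_NR^{-N},\qquad R\ge2,\quad0<\tau<\rho.
\end{equation}

For $|\tau|<\rho/2$, the set $\cX$ contains a polydisc around $(0,0,\tau)$ with radii $c|\tau|^q$, $c$ and $|\tau|/2$ in $z$, $t$ and $\tau$ respectively. On it, $\psi\le C\log R$. Therefore
$$
e_\tau(F)=\tau^{2q+1}F(0,0,\tau)
$$
is a linear form on $\cH$ of norm at most $R^*$. It extends holomorphically to $\tau=0$, with Taylor coefficients $O(R^*)$. Represent it by a vector of $\cV$. Proposition \ref{iso} then gives
$$
\mathcal K_R=(\cG_\tau^{-1}e_\tau,e_\tau).
$$
Insert (\ref{gramexp}), and expand in a Neumann series around $A_0+LB_0$. By Proposition \ref{gap}, for every $J$ and $0<\tau<1/R^*$,
\begin{equation}\label{B}
\mathcal K_R=\sum_{j=0}^J\tau^jL^jF_{j,R}(L)+O(R^*\tau^{J+1/2}).
\end{equation}
Here $F_{j,R}$ is holomorphic and $O(R^*)$ on $|L|>C_3\log R$, including $L=\infty$, and it is real for real $L$. It remains to let $R\to\infty$.

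\begin{lem}\label{cauchy}
There is $C_4$ such that, for all $j$ and $N$,
$$
|F_{j,2R}(L)-F_{j,R}(L)|\le C_{j,N}R^{-N},\qquad|L|\ge C_4\log R.
$$
\end{lem}

\begin{proof}
Call the difference $\Delta_j$, and assume the estimate for smaller indices. Let $m$ be large, and let $R^{-2m}\le\tau\le R^{-m}$. By (\ref{A}), (\ref{B}) with $J=j$, and the induction hypothesis,
$$
|\Delta_j(L)|\le C_{j,m}R^{C_j-m/2},
$$
with $C_j$ independent of $m$.

As a function of $\varsigma=2C_3(\log R)/L$, the difference $\Delta_j$ is holomorphic and $O(R^{C_j})$ in the unit disc. The last estimate holds on a segment $[c/m,2c/m]$. Seen from any point of $|\varsigma|\le1/2$, this segment has harmonic measure at least $c'/\log m$. The two constants theorem gives
$$
|\Delta_j|\le C_{j,m}R^{C_j-c'm/(2\log m)},\qquad|\varsigma|\le1/2.
$$
As $m$ is arbitrary, the lemma follows with $C_4=4C_3$.
\end{proof}

Fix $j$. Write $F_{j,2^i}-F_{j,2^{i-1}}=\sum_{l\ge0}b_{i,l}L^{-l}$ for $i\geq 1$, with the convention $F_{j,1}=0$. By the lemma and Cauchy's inequalities,
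\begin{equation}\label{b}
|b_{i,l}|\le C_N2^{-Ni}(C_4i)^l\qquad\text{for every }N.
\end{equation}
Since $(C_4i)^l\le\varepsilon^l\,l!\,e^{C_4i/\varepsilon}$, we obtain
\begin{equation}\label{bsum}
\sum_i|b_{i,l}|\le\sum_iC_N2^{-Ni}(C_4i)^l\le C_\varepsilon\varepsilon^l\,l!,
\end{equation}
for $N$ large depending on $\varepsilon$. So $b_l=\sum_ib_{i,l}$ satisfies (\ref{symb}).

Given $J$, choose $R=2^{i_0}\asymp h^{-\epsilon}$. We take $\epsilon>0$ so small that (\ref{A}) and (\ref{B}) apply, that the remainder in (\ref{B}) is $o(\tau^J)$, and that $C_4i_0\le L/2$. Then $\mathcal K-\mathcal K_R=O(h^\infty)$, and
$$
F_{j,R}(L)-\sum_{l\le L}b_lL^{-l}=\sum_{i\le i_0}\sum_{l>L}b_{i,l}L^{-l}-\sum_{i>i_0}\sum_{l\le L}b_{i,l}L^{-l}.
$$
In the first sum, the bounds (\ref{b}) for the terms decrease geometrically in $l$. By (\ref{bsum}) with $l=\lfloor L\rfloor+1$, that sum is $O_\varepsilon(\varepsilon^L)$ for every $\varepsilon>0$. In the second sum $L^{-l}\le1/l!$, so it is at most $\sum_{i>i_0}C_N2^{-Ni}e^{C_4i}$. Both sums are thus $O(h^\infty)$.

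Let $a^j$ be the logarithmic symbol $L^j\sum_lb_lL^{-l}$. Shifting the point of truncation by $j$ costs $O(h^\infty)$. We have shown that
$$
\mathcal K=\sum_{j\le J}\tau^ja^j(L)+o(\tau^J)
$$
for every $J$, with $\tau=h^{1/2q}$.

The symbols do not all vanish. Indeed, for a fixed large $R$, Proposition \ref{loc} and the test function $1$ give $K_h(0)\ge K_{h,R}/2\ge c>0$. Discarding the initial zero symbols, we obtain (\ref{exp}) with $p=2q$.

By (\ref{symb}), the realization $a(L)$ has the series $a$ as its asymptotic expansion in powers of $1/L$. This determines $\kappa$ and $a^0$, hence the function $a^0(L)$, and then $a^1,a^2,\dots$ in turn. Finally, two weights with the same Taylor series at $0$ lead to the same sets $U_R$. For $R=h^{-\epsilon}$ the weights differ there by $O(h^\infty)$. By Proposition \ref{loc}, they have the same expansion. This finishes the proof of Theorem \ref{main}.

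\medskip\noindent
\emph{Proof of Corollary \ref{cor}.} Trivialize $K_X$ and $\mathcal L$ near $x_0$. The set $\Omega$ entered the argument only in Proposition \ref{loc}, through (\ref{hor}), with a perturbation $\psi_\lambda$ of the weight which is constant outside a small ball. On a projective manifold, the same estimate holds for $(n,1)$-forms with values in a line bundle with a semipositive singular metric, the curvature current taking the place of $\dd\psi$ \cite[Th\'eor\`eme 5.1]{Dem}. The rest of the proof is unchanged. \hfill$\Box$

\begin{thebibliography}{99}\small
\bibitem{Bar} D. Barlet, D\'eveloppement asymptotique des fonctions obtenues par int\'egration sur les fibres, Invent. Math. 68 (1982).
\bibitem{BBSj} R. Berman, B. Berndtsson, J. Sj\"ostrand, A direct approach to Bergman kernel asymptotics for positive line bundles, Ark. Mat. 46 (2008).
\bibitem{BL} B. Berndtsson, L. Lempert, A proof of the Ohsawa--Takegoshi theorem with sharp estimates, J. Math. Soc. Japan 68 (2016).
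\bibitem{Bl} Z. B\l ocki, Cauchy--Riemann meet Monge--Amp\`ere, Bull. Math. Sci. 4 (2014).
\bibitem{Cat84} D. Catlin, Global regularity of the $\db$-Neumann problem, Proc. Sympos. Pure Math. 41 (1984).
\bibitem{Cat99} D. Catlin, The Bergman kernel and a theorem of Tian, in Analysis and geometry in several complex variables, Birkh\"auser, 1999.
\bibitem{Chi} Y.-L. Chiang, Bergman kernel asymptotics for semipositive line bundles near curvature-degenerate points, arXiv:2609.24869.
\bibitem{CKN} K. Cho, J. Kamimoto, T. Nose, Asymptotics of the Bergman function for semipositive holomorphic line bundles, Kyushu J. Math. 65 (2011).
\bibitem{DA} J. D'Angelo, Real hypersurfaces, orders of contact, and applications, Ann. of Math. 115 (1982).
\bibitem{Del} A. Deleporte, Toeplitz operators with analytic symbols, J. Geom. Anal. 31 (2021).
\bibitem{DHS} A. Deleporte, M. Hitrik, J. Sj\"ostrand, A direct approach to the analytic Bergman projection, arXiv, April 2020.
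\bibitem{Dem} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem{DF} K. Diederich, J. E. Forn\ae ss, Pseudoconvex domains with real-analytic boundary, Ann. of Math. 107 (1978).
\bibitem{FS} J. E. Forn\ae ss, B. Stens\o nes, Maximally tangent complex curves for germs of finite type $C^\infty$ pseudoconvex domains in $\C^3$, Math. Ann. 347 (2010).
\bibitem{Her} G. Herbort, Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\C^3$ of finite type, Manuscripta Math. 45 (1983).
\bibitem{Ho65} L. H\"ormander, $L^2$ estimates and existence theorems for the $\db$ operator, Acta Math. 113 (1965).
\bibitem{HM} C.-Y. Hsiao, G. Marinescu, Asymptotics of spectral function of lower energy forms and Bergman kernel of semi-positive and big line bundles, Comm. Anal. Geom. 22 (2014).
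\bibitem{HS} C.-Y. Hsiao, N. Savale, Bergman--Szeg\H o kernel asymptotics in weakly pseudoconvex finite type cases, arXiv:2009.07159.
\bibitem{Kam} J. Kamimoto, Newton polyhedra and the Bergman kernel, Math. Z. 246 (2004).
\bibitem{Lip} J. Lipman, Rational singularities, with applications to algebraic surfaces and unique factorization, Publ. Math. IH\'ES 36 (1969).
\bibitem{MS} G. Marinescu, N. Savale, Bochner Laplacian and Bergman kernel expansion of semi-positive line bundles on a Riemann surface, arXiv:1811.00992.
\bibitem{OT} T. Ohsawa, K. Takegoshi, On the extension of $L^2$ holomorphic functions, Math. Z. 195 (1987).
\bibitem{RSV} O. Rouby, J. Sj\"ostrand, S. V\~u Ng\d oc, Analytic Bergman operators in the semiclassical limit, Duke Math. J. 169 (2020).
\bibitem{Sib} N. Sibony, Une classe de domaines pseudoconvexes, Duke Math. J. 55 (1987).
\bibitem{Sj82} J. Sj\"ostrand, Singularit\'es analytiques microlocales, Ast\'erisque 95 (1982).
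\bibitem{Z98} S. Zelditch, Szeg\H o kernels and a theorem of Tian, Int. Math. Res. Not. (1998).
\end{thebibliography}

\end{document}
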